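\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=purple]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ff}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{Jets of holonomy and contact deformations of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
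We determine which smooth foliations of closed $3$-manifolds can be deformed into contact structures, leaving aside only the foliations by planes and by cylinders. Apart from sphere leaves, the only obstruction is carried by torus leaves. It measures how much the direction of the holonomy turns along a sequence of tori accumulating on a given one. If this twisting is finite, there is a deformation that is smooth in all variables. If it is infinite, there is not even a $C^0$-continuous one.

In particular: (1) Every smooth Reebless foliation of a hyperbolic $3$-manifold deforms smoothly into contact structures of both signs. (2) Every closed oriented $3$-manifold has a smooth foliation that cannot be deformed into any contact structure. (3) Some taut foliations deform into positive contact structures but not into negative ones.

The proof treats the quadratic obstruction to extending a jet of a foliation along a compact leaf as a curvature, whose sign we prescribe.
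\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\ff$ be a cooriented foliation of a closed oriented $3$-manifold $M$. Eliashberg and Thurston \cite{ET} proved that $T\ff$ is a $C^0$-limit of contact structures, unless $\ff$ is the foliation of $S^2\times S^1$ by spheres. Their theorem is the main bridge between foliations and contact topology, and it has since been extended to foliations of low regularity \cite{Bow1,KR}. It produces a sequence of contact structures, which may be pairwise non-isotopic. It is natural to ask for a path.

\begin{definition}
A \textbf{smooth deformation} of $\ff$ is a family of plane fields $\xi_t$, smooth on $M\times[0,t_0]$, such that $\xi_0=T\ff$ and $\xi_t$ is a positive contact structure for $t>0$. In a \textbf{continuous deformation}, each $\xi_t$ is still smooth, but $t\mapsto\xi_t$ is only required to be $C^0$-continuous.
\end{definition}

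\begin{question}\label{q:main}
Which foliations can be deformed into contact structures?
\end{question}

Eliashberg and Thurston constructed deformations for foliations with enough holonomy, for instance when each minimal set contains a loop with non-trivial linear holonomy. The possibility that every foliation other than the one by spheres can be deformed is raised in \cite[Section 3]{Etn1}. Vogel \cite[Corollary 9.11]{Vog} showed that linear foliations of $T^3$ without closed leaves are exceptions; see also \cite[Introduction]{Mas}. The main remaining difficulty comes from compact leaves with degenerate holonomy. The approximation theorem handles these by first replacing $\ff$ with a different foliation, which does not help with Question \ref{q:main}.

\subsection{Twisting of torus leaves}
Between two consecutive torus leaves that are close to each other, the other leaves spiral in a definite direction, which is a ray in $H^1(T^2;\rr)$. Suppose that we cross the tori near a given torus leaf in order. We follow this ray, and we allow it to turn only in the sense in which a positive contact structure turns. The leaf has \emph{finite twisting} if this can be done with a finite total angle; see Definition \ref{def:twist}. An isolated torus leaf always has finite twisting.

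\begin{theorem}\label{th:main}
Let $\ff$ be a smooth cooriented foliation of a closed, connected, oriented $3$-manifold. Assume that it is not a foliation by spheres, by planes or by cylinders. Then the following are equivalent:
\begin{enumerate}
\item $\ff$ has a smooth deformation.
\item $\ff$ has a continuous deformation.
\item Every torus leaf of $\ff$ has finite twisting.
\end{enumerate}
\end{theorem}

Foliations by planes or cylinders exist only on $T^3$ and on parabolic torus bundles, by theorems of Rosenberg and Hector; see \cite[Section 1]{Vog}. We do not decide which of them can be deformed. On every other manifold, Theorem \ref{th:main} answers Question \ref{q:main} completely for smooth foliations.

\subsection{Consequences}
No hypothesis is needed on the leaves of higher genus. There may be a Cantor set of them, with arbitrary holonomy.

\begin{corollary}
A foliation as in Theorem \ref{th:main} with at most finitely many torus leaves deforms smoothly into positive and into negative contact structures. This applies to all smooth Reebless foliations of closed hyperbolic $3$-manifolds.
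\end{corollary}

Indeed, such a foliation has finite twisting for both orientations of $M$, and the torus leaves of a Reebless foliation are incompressible by Novikov's theorem. In the other direction, Examples \ref{ex:every} and \ref{ex:chiral} give:

\begin{corollary}
Every closed oriented $3$-manifold carries a smooth foliation that cannot be continuously deformed into a contact structure of either sign. There is a taut foliation of $T^3$ that deforms smoothly into positive contact structures and has no continuous deformation into negative ones.
\end{corollary}

\subsection{The extension class as a curvature}
Our starting point is the work of Bischoff, del Pino and Witte \cite{BPW}. They encode the $k$-jet of a foliation along a leaf $\Sigma$ by a holonomy representation into $k$-jets of diffeomorphisms, or equivalently by a Maurer--Cartan element $\sum\eta_i\,x^{i+1}\partial_x$. They show that its extension to the next order is obstructed by a quadratic class in $H^2$. On a closed surface, their first example of this class is the intersection pairing of $\eta_1$ and $\eta_2$.

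For a surface this obstruction has a sign. Up to normalisation it is the leading term of $\alpha\wedge d\alpha$, for a plane field $\ker\alpha$ extending the jet. We may therefore look for contact structures by perturbing the holonomy so that the obstruction becomes positive.

To do this for all orders at once, we record the holonomy of a leaf of genus $n$ as a curve $z(x)\in\cc^n\simeq H^1(\Sigma;\rr)$. The failure $\cR(z)$ of the surface group relation then satisfies
\begin{equation}\label{eq:intro}
\cR(z)=\omega(z,z')+O\big(|z''|\,|z|^2\big),
\end{equation}
where $\omega$ is the standard symplectic form (Proposition \ref{prop:expansion}). The compact leaves are the zeros of $z$. We have to remove these zeros while keeping the angular velocity of $z$ positive.

\subsection{Leaves of finite order and flat leaves}
If some jet of the holonomy is non-trivial, then $z=x^j\zeta$ with $\zeta(0)\ne0$, and we remove the zero by perturbing the factor $x^j$. The remaining compact leaves are \emph{flat}. Near them we shrink $z$ almost to zero. This is a very small perturbation, and it makes the error in \eqref{eq:intro} negligible.

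What is left is a problem about positively turning curves in $S^{2n-1}$. It can always be solved for $n\ge2$, whereas for $n=1$ the total angle is an invariant. This accounts for the special role of tori.

\subsection*{Relation to other work}
The results of \cite{BPW} motivate our approach but are not used in the proofs. The propagation of the contact condition along tangent paths is due to Altschuler \cite{Alt} and to Eliashberg and Thurston \cite{ET}. Parametric versions appear in \cite{Bow2}. Creating curvature by comparing a holonomy map with a conjugate of itself is also an idea from \cite{ET}. The grouping of compact leaves into packets follows Bonatti and Firmo \cite{BF}, and the spirals in Lemma \ref{lem:curves} are modelled on those of Nash \cite{Nash}.

Vogel \cite{Vog} related torus leaves to the Giroux torsion of approximating contact structures, and proved that the approximation is unique up to isotopy in their absence. He excludes the same foliations as we do. His theorem is the closest predecessor of ours, but uniqueness up to isotopy does not provide a path converging to $\ff$. The converse of Question \ref{q:main} was answered by Etnyre \cite{Etn2}: every contact structure is a deformation of some foliation.

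\subsection*{Structure of the article}
Section \ref{sec:leaves} defines twisting and gives examples. Section \ref{sec:curvature} proves \eqref{eq:intro} and explains how to turn perturbations of the holonomy into plane fields. Section \ref{sec:obstruction} shows that infinite twisting obstructs deformations. Section \ref{sec:deform} deforms the holonomy near compact leaves, and Section \ref{sec:global} proves Theorem \ref{th:main}. Appendix \ref{app} contains the form of the linear theory of \cite{ET} that we need.

\section{Compact leaves and their twisting}\label{sec:leaves}
We first set up notation for the holonomy of a compact leaf (Subsection \ref{ssec:packets}). We then define twisting (Subsection \ref{ssec:twist}) and compute it in two examples (Subsection \ref{ssec:examples}).

\subsection{Conventions}
Everything is smooth unless stated otherwise. Leaves are oriented so that their orientation, followed by the coorientation, is that of $M$. A \textbf{positive confoliation} is a plane field $\ker\alpha$ with $\alpha\wedge d\alpha\ge0$. A loop in a leaf is \textbf{hyperbolic} if its linear holonomy is non-trivial. We decrease $t_0$ whenever convenient, and $O(t^\infty)$ means $O(t^N)$ for every $N$.

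We will often use the following device. Let $w_t$, $t\in(0,t_0]$, be a smooth family of functions or forms on a compact set. Let $\eps_0(t)$ be locally bounded below by positive constants. Then there is a smooth function $0<\eps(t)<\eps_0(t)$ such that $\eps(t)w_t$ extends smoothly to $t=0$, vanishes there to infinite order, and is as small as we wish in any given $C^r$ norm. To see this, take a locally finite partition of unity of $(0,t_0]$ and multiply its terms by rapidly decreasing constants. We then say that $\eps(t)$ is \textbf{sufficiently small}.

\subsection{Packets}\label{ssec:packets}
Let $\Sigma$ be a compact leaf of genus $n\ge1$. Choose a neighbourhood $\Sigma\times I$ whose intervals are positively transverse to $\ff$, and let $x$ be the coordinate on the interval over a base point $o$. Choose standard loops $a_m,b_m$ at $o$ that cut $\Sigma$ into a polygon. A plane field transverse to the intervals has holonomy maps
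\[
f_m=\id+X_m,\qquad g_m=\id+Y_m
\]
along them. We label the loops so that the clockwise holonomy around the polygon is
\[
R=[f_1,g_1]\circ\dots\circ[f_n,g_n],\qquad [f,g]:=gfg^{-1}f^{-1}.
\]
For a torus this means that $(b_1,a_1)$ is a positive basis.

\begin{definition}
The \textbf{displacement} of these maps is $z=(X_m+\ii Y_m)_{m}$, with values in $\cc^n$. Their \textbf{curvature} is $\cR(z)=R-\id$.
\end{definition}

From now on $z$ denotes the displacement of $\ff$, unless it is introduced otherwise. Thus $\cR(z)=0$. Near $\Sigma$, the leaf through a zero of $z$ is a graph over $\Sigma$. If $z(x)\neq0$, some generator or its inverse moves $x$ towards $\Sigma$ with an infinite orbit, so the leaf through $x$ is not compact.

The \textbf{order} of a compact leaf is the order of the corresponding zero of $z$. It exceeds $k$ exactly when the $k$-jet of the holonomy representation is trivial. A leaf of infinite order is \textbf{flat}. Leaves of finite order are isolated among compact leaves, and leaves of order one contain a hyperbolic loop.

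The same description applies when $\Sigma\times I$ is a neighbourhood of a product family $\Sigma\times[0,1]$ of leaves.

\begin{definition}
Let $p\le p'$ be zeros of $z$ such that some neighbourhood of $[p,p']$ contains no zeros outside $[p,p']$. The closed region between the leaves through $p$ and $p'$ is a \textbf{packet}.
\end{definition}

\begin{lemma}\label{lem:packets}
Fix constants $\eps_n>0$. Suppose that $\ff$ has no sphere leaf and has a non-compact leaf. Then the compact leaves lie in finitely many disjoint packets, each of one of the following types:
\begin{enumerate}
\item a single leaf of finite order;
\item a packet of genus $n$ that contains a flat leaf, with $\|z\|_{C^2}\le\eps_n$ near $[p,p']$.
\end{enumerate}
\end{lemma}
\begin{proof}
The union $K$ of the compact leaves is compact by Haefliger's theorem \cite{Hae}. Its space of leaves is locally a closed subset of a line. Since $K\ne M$, each component of $K$ is a leaf or a product family of leaves.

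Consider a component made of flat leaves. There are points with $z\neq0$ arbitrarily close to it on both sides, so it lies in a packet satisfying the bound in (2). The compact leaves of a packet form an open and closed subset of $K$, and finitely many such sets cover the flat leaves. Remove the overlaps and subdivide, so that each piece consists of all the zeros in some interval. Discard the pieces without flat leaves. The part of $K$ that is not covered is compact and consists of isolated leaves, so it has finitely many leaves.

Finally, if two of the resulting packets met, one of them would contain a boundary leaf of the other. This is impossible, because they have no compact leaf in common.
\end{proof}

\subsection{Twisting}\label{ssec:twist}
Suppose that $n=1$, and drop the index $m$. A \textbf{gap} is a component $G$ of $\{z\neq0\}$ whose two endpoints are zeros of $z$. The commuting maps $f$ and $g$ preserve $G$. One of them has no fixed point in $G$. Otherwise the $g$-orbit of a fixed point of $f$ would accumulate in $G$, at a common fixed point.

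Translation numbers relative to that generator give a vector $\tau_G\in\rr^2\setminus\{0\}=\cc\setminus\{0\}$ such that, for $v\in\zz^2$,
\begin{equation}\label{eq:tau}
v\cdot\tau_G>0\quad\Longrightarrow\quad f^{v_1}g^{v_2}>\id\ \text{ on }G.
\end{equation}
This property determines $\tau_G$ up to a positive factor. It also implies that $z\cdot\tau_G>0$ on $G$.

\begin{definition}\label{def:twist}
A torus leaf has \textbf{finite twisting} if there is a bounded non-decreasing function $\vartheta$, defined on the ordered set of the gaps contained in some neighbourhood of the leaf, such that $\vartheta(G)$ is an argument of $\tau_G$ for every $G$.
\end{definition}

A change of loops acts on the vectors $\tau_G$ through $\mathrm{SL}_2(\zz)$. Hence the condition does not depend on our choices. It does depend on the orientation of $M$.

\begin{lemma}\label{lem:ends}
Let $e$ be an endpoint of a gap $G$.
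\begin{enumerate}
\item If $z'(e)=0$, then the direction of $z(x)$ tends to that of $\tau_G$ as $x\to e$ in $G$.
\item If $e$ has finite order $j$ and separates $G$ from a gap $G'$, then $\tau_{G'}$ is a positive multiple of $(-1)^j\tau_G$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $z'(e)=0$, then $f^{v_1}g^{v_2}(x)-x=v\cdot z(x)+o(|z(x)|)$ as $x\to e$. By \eqref{eq:tau}, any limit direction $u$ satisfies $v\cdot u\ge0$ whenever $v\cdot\tau_G>0$. This proves (1), and also (2) for $j\ge2$. If $j=1$, comparing derivatives at $e$ in \eqref{eq:tau} shows that the two vectors point along $(\log f'(e),\log g'(e))$ and along its negative.
\end{proof}

\subsection{Examples}\label{ssec:examples}
\begin{example}\label{ex:every}
Every closed oriented $3$-manifold has a smooth foliation \cite{Lic}. Near a closed transversal, the foliation is $\ker d\phi$ on $D^2\times S^1$. Replace it there by the kernel of the integrable form
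\[
\cos\lambda(r)\,d\phi+\sin\lambda(r)\,dr,
\]
where $r$ is the radius. We take $\lambda=0$ near $r=0$ and near $r=1$, and
\[
\lambda(r)=\tfrac\pi2+e^{-1/(r-r_0)^2}\sin\tfrac1{r-r_0}
\]
near some $r_0\in(0,1)$. The tori $\{\lambda=\pi/2\}$ are leaves. The vector $\tau_G$ changes sign from each gap near $r_0$ to the next, so the leaf $\{r=r_0\}$ has infinite twisting for both orientations of $M$.
\end{example}

\begin{example}\label{ex:chiral}
Let $G_1<G_2<\cdots$ be adjacent open intervals in a proper arc of $S^1$. Let $\theta_k$ be a bounded, strictly increasing sequence. Choose functions $\varphi_k$ that are positive on $G_k$, vanish elsewhere, and tend to zero fast enough. Then
\[
dx-\sum_k\varphi_k(x)\big(\cos\theta_k\,dy_1+\sin\theta_k\,dy_2\big)
\]
defines a smooth taut foliation of $T^3$, and the class $\tau_{G_k}$ has direction $(\cos\theta_k,\sin\theta_k)$. For one orientation of $T^3$, all torus leaves have finite twisting. For the other, $\vartheta$ has to increase by almost $2\pi$ at each late step, so the twisting is infinite.
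\end{example}

\section{The curvature of a displacement}\label{sec:curvature}
In this section we expand $\cR$ (Subsection \ref{ssec:expansion}). We then show that displacements with $\cR\ge0$ come from positive confoliations (Subsection \ref{ssec:realise}).

\subsection{The quadratic term}\label{ssec:expansion}
Write $\omega(u,v)=\operatorname{Im}\sum\bar u_mv_m$. Away from the zeros of a displacement $z$, set
\[
\cQ(z)=\frac{\cR(z)}{|z|^2},\qquad \Omega(z)=\frac{\omega(z,z')}{|z|^2}.
\]
For a non-vanishing complex function $\mu$ we have
\begin{equation}\label{eq:mult}
\Omega(\mu z)=\Omega(z)+(\arg\mu)'.
\end{equation}

\begin{proposition}\label{prop:expansion}
There is a constant $C_0$, depending only on $n$, with the following property. Let $z$ be any displacement with $|z'|\le1/2$, and let $V(x)$ be the interval of radius $C_0|z(x)|$ around $x$. Then $\cR(z)(x)$ depends only on $z|_{V(x)}$, and:
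\begin{enumerate}
\item $|\cQ(z)(x)-\Omega(z)(x)|\le C_0\sup_{V(x)}|z''|$.
\item $\cQ(z)=\Omega(z)+B_{z',z''}(z/|z|)+O(|z|)$, uniformly on $C^3$-bounded sets of displacements. Here $B_{u,v}$ is a real quadratic form that depends continuously on $(u,v)$ and vanishes when $v=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Each of the $4n$ letters of $R$ moves a point $y$ by at most $2|z(y)|\le2|z(x)|+|y-x|$. Hence the evaluation of $R(x)$ takes place within distance $O(|z(x)|)$ of $x$.

Replace each $f_m$ and $g_m$ by its affine approximation at $x$. This changes $R(x)$ by $O(|z(x)|^2\sup_{V(x)}|z''|)$. For the affine maps, $g_mf_m-f_mg_m$ is the constant $(X_mY_m'-Y_mX_m')(x)$, so $[f_m,g_m]$ is exactly the translation by this amount. The composition of these translations is the translation by $\omega(z(x),z'(x))$. This proves (1).

For (2), use Taylor polynomials of degree two, which changes $R(x)$ by $O(|z(x)|^3)$. For small $z(x)$, the result is a smooth function of $(z(x),z'(x),z''(x))$. Expand it to second order in its first argument. By (1), the constant term vanishes, the linear term is $\omega(z,z')$, and the quadratic term vanishes when $z''(x)=0$.
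\end{proof}

\subsection{From displacements to confoliations}\label{ssec:realise}
\begin{proposition}\label{prop:realise}
Let $N$ be a neighbourhood of a packet. There is a neighbourhood $J$ of $[p,p']$ with the following property. Let $z_t$ be a smooth family of displacements with $z_0=z$ and $\cR(z_t)\ge0$, equal to $z$ outside a fixed compact subset of $J$. Then, for small $t$, there is a smooth family of positive confoliations $\xi_t$ such that:
\begin{enumerate}
\item $\xi_0=T\ff$, and $\xi_t=T\ff$ outside a fixed compact subset of $N$.
\item The holonomy of $\xi_t$ along the loops $a_m,b_m$ has displacement $z_t$.
\item If $\cR(z_t)(x)>0$, then a path tangent to $\xi_t$ joins $(o,x)$ to a point where $\xi_t$ is contact.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\Sigma=S\cup D$, where $D=[-1,1]^2$ is a positively oriented square, $S$ is a disc with one band for each loop, and $S\cap D$ is a thin collar $A$ of $\partial D$. We put $o$ at the corner $(-1,-1)$ and take the loops outside the interior of $D$. Let $\chi$ be a non-decreasing step function from $0$ to $1$ that is constant outside $[-\frac12,\frac12]$ and has $\chi'(0)>0$.

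\emph{Over $S$.} Let $f$ be one of the generators, let $f_t$ be its perturbation, and set $k=f^{-1}f_t$. Trivialise $\ff$ over the corresponding band by parallel transport from $o$. Let $\sigma\in[-1,1]$ be the coordinate along the core of the band. Replace the leaves $\{x=c\}$ by the graphs $x=c+\chi(\sigma)(k(c)-c)$. Doing this for all bands gives a flat connection $\xi^S$ over $S$ with displacement $z_t$. Its clockwise holonomy around $A$ is $R_t=\id+\cR(z_t)$.

\emph{Over $D$.} Trivialise $\ff$ over $D$. Put $\Phi_{y_1}=\id+\chi(y_1)\cR(z_t)$ and
\[
H(y_1,x)=(\partial_{y_1}\Phi_{y_1})\big(\Phi_{y_1}^{-1}(x)\big)\ge0.
\]
The form $\alpha=dx-\chi(y_2)H\,dy_1$ satisfies
\[
\alpha\wedge d\alpha=\chi'(y_2)\,H\,dy_1\wedge dy_2\wedge dx.
\]
Thus $\xi^D=\ker\alpha$ is a positive confoliation. It is flat over $A$, with clockwise holonomy $R_t$. It satisfies (3): go up the left side, along the top to $y_1=0$, and then down to the centre.

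\emph{Gluing.} The two flat connections over $A$ have the same holonomy. Parallel transport therefore defines a fibrewise diffeomorphism $\Psi$ over $A$ that is the identity over $o$ and carries $\xi^D$ to $\xi^S$. Extend it over $D$ by $\id+\beta(\Psi-\id)$, where $\beta$ is a cut-off function supported in $A$ and equal to $1$ near $\partial D$. Let $\xi_t$ be $\Psi_*\xi^D$ over $D$ and $\xi^S$ elsewhere.

All these operations are smooth in $t$ and trivial at $t=0$. They use parallel transport only along paths of bounded length, and the parallel transport of $\ff$ preserves the packet. Hence they change nothing outside a compact subset of $N$, provided that $J$ and $t$ are small.
\end{proof}

\section{The obstruction}\label{sec:obstruction}
We now show that a deformation bounds the twisting. The holonomy of a contact structure has a nowhere vanishing displacement, and the argument of this displacement is almost monotone.

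\begin{theorem}\label{th:obstruction}
If $\ff$ has a continuous deformation, then all its torus leaves have finite twisting.
\end{theorem}

\subsection{Crossing a ray}
\begin{lemma}\label{lem:crossing}
Let $f=\id+X$ and $g=\id+Y$ be increasing maps with $gf>fg$. Then $X+\ii Y$ has no zeros; let $\theta$ be a continuous argument of it. Suppose that $x_1<x_2$ and $\theta(x_1)\ge2\pi k>\theta(x_2)$ for some $k\in\zz$. Then $\theta(x_2)>2\pi k-\pi/2$, and $Y$ has a zero $y$ with $y<x_2<f(y)$.
\end{lemma}
\begin{proof}
A common fixed point would contradict $gf>fg$. Let $y$ be the last point of $[x_1,x_2]$ with $\theta(y)=2\pi k$. Then $g(y)=y$ and $f(y)>y$. The map $f$ has no fixed point in $[y,f(y)]$, so $|\theta-2\pi k|<\pi/2$ on this interval. Moreover $g(f(y))>f(g(y))=f(y)$, so $\theta(f(y))>2\pi k$. By the choice of $y$, this forces $f(y)>x_2$. Both claims follow.
\end{proof}

\subsection{Proof of Theorem \ref{th:obstruction}}
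If all leaves are compact there are no gaps, so we may use Lemma \ref{lem:packets}. Consider a packet of tori, and choose $x_-<p$ and $x_+>p'$ close to it. For small $t$, the holonomy maps $f_t,g_t$ of $\xi_t$ are defined on a fixed neighbourhood of $[x_-,x_+]$. They depend continuously on $t$ in the $C^0$ topology, by uniqueness of solutions of smooth ODEs.

Over the square, choose coordinates in which $\xi_t=\ker(dx-H\,dy_1)$. For $t>0$ the contact condition reads $\partial_{y_2}H>0$. Comparing the parallel transport along the top and bottom sides gives
\begin{equation}\label{eq:positive}
g_tf_t>f_tg_t\qquad(t>0).
\end{equation}

The displacement $z_t$ therefore has an argument $\theta_t(x)$ that is continuous on $(0,t_0]\times[x_-,x_+]$. Wherever $z(x)\ne0$, it has a limit $\theta(x)$ as $t\to0$. For each gap $G$ of the packet, pick $x_G\in G$. Continue the argument $\theta(x_G)$ along the segment from $z(x_G)$ to $\tau_G$, and call the result $\vartheta(G)$. We show that $\vartheta$ is bounded and non-decreasing.

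\emph{Boundedness.} Lemma \ref{lem:crossing} gives $\theta_t(x_2)\ge\theta_t(x_1)-3\pi$ whenever $x_1<x_2$. Hence $\theta(x_-)-3\pi\le\theta(x_G)\le\theta(x_+)+3\pi$.

\emph{Change of basis.} Fix gaps $G_1<G_2$, with chosen points $x_1,x_2$. The moves
\[
(f,g)\mapsto(fg^{\pm1},g),\qquad(f,g)\mapsto(f,gf^{\pm1})
\]
preserve \eqref{eq:positive} and generate $\mathrm{SL}_2(\zz)$. We claim that they preserve the sign of $\vartheta(G_2)-\vartheta(G_1)$.

Consider the first move; the second is symmetric. Let $\tilde z_t$ be the new displacement and let $E(X,Y)=(X\pm Y,Y)$. The curves $\tilde z_t$ and $Ez_t$ have the same second coordinate, and they coincide where it vanishes. So the linear homotopy between them avoids $0$.

The triangle with vertices $\tilde z(x_i)$, $Ez(x_i)$ and $E\tau_{G_i}$ also avoids $0$. If the second coordinate of $\tau_{G_i}$ is non-zero, the three second coordinates have the same sign by \eqref{eq:tau}. If it is zero, the triangle meets the real axis only in positive multiples of $\tau_{G_i}$. The new values of $\vartheta$ are therefore the images of the old ones under a lift of $E$ to arguments. This lift is increasing, which proves the claim.

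\emph{Monotonicity.} Suppose that $\vartheta(G_2)<\vartheta(G_1)$. Choose a rational ray with an argument strictly between these two values, and not parallel to $\tau_{G_1}$ or $\tau_{G_2}$. After a change of basis, this argument is $0$.

By \eqref{eq:tau}, $Y$ now has no zero in $G_i$ and has the sign of the second coordinate of $\tau_{G_i}$. So $\theta(x_i)$ and $\vartheta(G_i)$ lie in the same component of $\rr\setminus\pi\zz$. It follows that $\theta_t(x_1)>0>\theta_t(x_2)$ for small $t$. By Lemma \ref{lem:crossing}, $g_t$ has a fixed point between $f_t^{-1}(x_2)$ and $x_2$. Letting $t\to0$, we obtain a zero of $Y$ in $G_2$, a contradiction. \qed

\section{Deforming the holonomy}\label{sec:deform}
This section contains the main construction. We fix the constants $\eps_n$ of Lemma \ref{lem:packets}, small enough in terms of $n$ for the estimates below; in particular $\eps_n\le1/16$ and $10C_0\eps_n\le1$.

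\begin{theorem}\label{th:deform}
Consider a packet from Lemma \ref{lem:packets} that is not a leaf of order one. If its leaves are tori, assume that they have finite twisting. Let $J$ be a small open interval around $[p,p']$. Then there are a neighbourhood $J_0\subset J$ of $[p,p']$ and a smooth family $z_t$, $t\in[0,t_0]$, such that:
\begin{enumerate}
\item $z_0=z$, and $z_t=z$ outside a fixed compact subset of $J$.
\item $\cR(z_t)\ge0$.
\item For $t>0$, the displacement $z_t$ has no zeros in $J$, and $\cR(z_t)>0$ on $J_0$.
\end{enumerate}
\end{theorem}

We first make $\cQ$ positive (Subsection \ref{ssec:shear}). We then remove the zeros of finite order (Subsection \ref{ssec:finite}), and finally the flat ones (Subsections \ref{ssec:curves} and \ref{ssec:flat}). We take $J$ so small that $|z'|\le\eps_n$ near its closure.

\subsection{Creating curvature}\label{ssec:shear}
Directly from the definition of the commutator,
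\begin{equation}\label{eq:moves}
kf\ge fk\ \Longrightarrow\ [f,gk]\ge[f,g],\qquad\quad gh\ge hg\ \Longrightarrow\ [fh,g]\ge[f,g].
\end{equation}
All our maps are uniformly bi-Lipschitz. Hence replacing $g_m$ by $g_mk$, with $kf_m\ge f_mk$, increases $\cR(x)$ by at least a fixed multiple of $(kf_m-f_mk)(y)$. Here $y$ is the image of $x$ under a word of bounded length in the generators and $k$. The same holds for the second move.

\begin{lemma}\label{lem:shear}
Let $f=\id+X$, with $|X'|\le1/2$, $|X''|\le K$ and $X(p_0)=0$. Let $\psi$ be non-decreasing on each side of $p_0$, and suppose that $\psi X$ is smooth. For small $s\ge0$, set $k=\id+s\psi X$ and $h=\id-s\psi X$. Then both $kf-fk$ and $fh-hf$ are at least
\[
\tfrac s2\,|X|\,|\psi\circ f-\psi|-\tfrac K2\,s|\psi|\,(1+s|\psi|)\,X^2.
\]
\end{lemma}
\begin{proof}
With $v=s\psi X$, we have
\[
(kf-fk)(x)=v(f(x))-v(x)-\big(X(x+v(x))-X(x)\big).
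\]
By Taylor's theorem, $X\circ f=X+X'X+r_1$ and $X(x+v)-X(x)=X'v+r_2$, with $|r_1|\le KX^2/2$ and $|r_2|\le Kv^2/2$. Therefore
\[
kf-fk=s\,(\psi\circ f-\psi)\,(X\circ f)+s\psi r_1-r_2.
\]
Since $f$ preserves each side of $p_0$, we have $(\psi\circ f-\psi)X\ge0$. The function $X\circ f$ has the sign of $X$ and at least half its size. This proves the first bound. Changing the sign of $v$ gives the second.
\end{proof}

\begin{lemma}\label{lem:stage1}
There is a smooth family $z^1_t$ satisfying (1) and (2) of Theorem \ref{th:deform}, with the following properties for $t>0$. Its zeros are those of $z$, their orders do not depend on $t$, and the flat zeros are those of $z$. Moreover, $\cQ(z^1_t)\ge ct^2$ on a fixed neighbourhood $J_0$ of $[p,p']$, for some $c>0$.
\end{lemma}
\begin{proof}
Put $s=t^2$. We let $c$ denote various positive constants.

\emph{A leaf of finite order $j\ge2$.} We may assume that $p=0$. Some generator has a displacement of order exactly $j$. We treat the case where it is $f=f_m$; for $g_m$ one uses the second move in \eqref{eq:moves}.

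Take $\psi=-\chi(x)/x$, where $\chi$ is supported in $[-\ell,\ell]$, equals $1$ near $0$ and is non-increasing in $|x|$. Since $|X|\le|x|/2$, we have $|\psi\circ f-\psi|\ge|\psi||X|/(2|x|)$. If $K(\ell+s)\le1/4$, Lemma \ref{lem:shear} gives
\[
kf-fk\ge\frac{s\chi X^2}{8x^2}.
\]
Replace $g_m$ by $g_mk$. The new curvature is non-negative, and it is at least $cs\,x^{2j-2}$ near $0$. The new displacement is $O(|x|^{j-1})$, has order exactly $j-1$ at $0$ for $s>0$, and has no other zero because $f$ is unchanged.

\emph{A packet with a flat zero $p_0$.} Choose a function $\psi$ with compact support in $J$, smooth up to $p_0$ on each side, such that
\[
\psi\ge0\ \text{ for }x<p_0,\qquad\psi\le0\ \text{ for }x>p_0,\qquad\psi'\ge|\psi|,
\]
and $|\psi|\ge c$ near $[p,p']$. The jump of $\psi$ is harmless, because we only multiply $\psi$ by functions that are flat at $p_0$. The differential inequality gives
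\[
|\psi\circ f-\psi|\ge(1-e^{-|X|})|\psi|\ge\tfrac12|X||\psi|.
\]
Taking $K=1/8$ and $s$ small, the bound in Lemma \ref{lem:shear} is at least $s|\psi|X^2/8$.

For each $m$ in turn, replace $g_m$ by $g_m\circ(\id+s\psi X_m)$. Then replace $f_m$ by $f_m\circ(\id-s\psi Y_m)$, using the new $Y_m$. No move decreases $\cR$, and the result satisfies
\begin{equation}\label{eq:rotate}
z^1_t=(1+\ii s\psi)\,z+O\Big(\big(s^2+s\sup\nolimits_{V(x)}|z'|\big)\,|z|\Big).
\end{equation}
In particular, the zeros and their orders are unchanged.

Given $x$ near $[p,p']$, consider the move that uses the largest real component of $z(x)$. The corresponding point $y$ is at distance $O(|z(x)|)$ from $x$. Since $\eps_n$ is small, that component has size at least $c|z(x)|$ at $y$. This move therefore increases $\cR(x)$ by at least $cs|z(x)|^2$.
\end{proof}

\subsection{Removing the zeros of finite order}\label{ssec:finite}
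Let $F\subset[p,p']$ be the compact set of flat zeros of $z$.

\begin{lemma}\label{lem:stage2}
There is a smooth family $z^2_t$ satisfying (1) and (2) of Theorem \ref{th:deform} that is flat along $F$. For $t>0$ its zero set is $F$, and $\cQ(z^2_t)\ge ct^2/2$ on $J_0\setminus F$. It differs from $z^1_t$ only in disjoint intervals around the zeros of finite order, and near the zeros of even order it has the same direction as $z^1_t$.
\end{lemma}
\begin{proof}
Let $e$ be a zero of $z^1_t$ of finite order $j$, and use a coordinate centred at $e$. Choose $V_e=[-2\sigma,2\sigma]\subset J_0$, with $2\sigma$ less than a third of the distance to the other zeros. These intervals are pairwise disjoint. On $V_e$ we have $z^1_t=x^j\zeta_t$, with $\zeta_t$ nowhere zero.

Let $\chi\ge0$ be supported in $[-\sigma,\sigma]$ and equal to $1$ near $0$. For $\delta>0$, replace $z^1_t$ on $V_e$ by $\rho_\delta\zeta_t$, where
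\[
\rho_\delta=\begin{cases}x^j+\delta\chi&\text{if $j$ is even,}\\ x^j-\ii\delta\chi&\text{if $j$ is odd.}\end{cases}
\]
The new displacement has no zero in $V_e$. The curvature is unchanged outside $V_e$, because there $V(x)$ has radius at most $2C_0\eps_n|x|\le|x|/5$.

We claim that $\cQ(\rho_\delta\zeta_t)\ge ct^2/2$ on $V_e$ for small $\delta$, locally uniformly in $t>0$. If not, the inequality fails along a sequence with $\delta\to0$ for which $x$ converges and $t$ tends to a positive limit. By continuity, the limit of $x$ is $0$.

Let $\zeta$ be the limit of $\zeta_t$, let $u=\zeta(0)/|\zeta(0)|$, and let $B$ be the quadratic form of Proposition \ref{prop:expansion} for the limit displacement at $0$. By \eqref{eq:mult},
\[
\cQ(\rho_\delta\zeta_t)=\Omega(\zeta)(0)+(\arg\rho_\delta)'+B\big(e^{\ii\arg\rho_\delta}u\big)+o(1).
\]
Letting $x\to0$ in Lemma \ref{lem:stage1} gives $\Omega(\zeta)(0)+B(u)\ge ct^2$. Moreover $(\arg\rho_\delta)'\ge0$ where $\chi=1$. There are three cases.
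\begin{itemize}
\item If $j$ is even, then $\arg\rho_\delta=0$.
\item If $j\ge3$, then $B=0$.
\item If $j=1$, then $(\arg\rho_\delta)'=\delta^{-1}\sin^2(\arg\rho_\delta)$. Along a subsequence, either this term tends to $+\infty$, or $e^{\ii\arg\rho_\delta}\to\pm1$.
\end{itemize}
Each case gives a contradiction, which proves the claim.

Now enumerate the zeros of finite order and modify them one after another. At the $k$-th zero, take $\delta=\delta_k(t)$ sufficiently small, so that the change is flat at $t=0$ and has $C^k$ norm at most $2^{-k-2}\eps_n$ in $(t,x)$. The changes have disjoint supports, and their sum converges in $C^\infty$. Each of them vanishes near $F$, so the sum is flat along $F$. The inequalities for $\cR$ pass to the limit.
\end{proof}

If $F$ is empty, this proves Theorem \ref{th:deform}. From now on $F$ is non-empty.

\subsection{Positively turning curves}\label{ssec:curves}
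Let $d(x)$ be the distance from $x$ to $F$. On $\{d\le6t\}$, all derivatives of $z$ and of $z^2$ in $(t,x)$ are $O(t^\infty)$. Proposition \ref{prop:expansion} thus gives
\begin{equation}\label{eq:omega}
\Omega(z^2_t)\ge ct^2/4\qquad\text{on }\{0<d\le5t\}.
\end{equation}
We now extend $z^2_t$ across $F$ as a positively turning curve, with no control on the size of the extension. This is the only step in which the genus matters.

\begin{lemma}\label{lem:curves}
There is a smooth nowhere vanishing family $\gamma_t:J\to\cc^n$, $t\in(0,t_0]$, such that $\gamma_t=z^2_t$ on $\{d\ge t\}$ and $\Omega(\gamma_t)>0$ on $\{d\le t\}$.
\end{lemma}
\begin{proof}[Proof for $n\ge2$]
The domain $(0,t_0]\times J$ has dimension $2<2n$. By transversality, we may change $z^2$ inside $\{d<t/2\}$ to a nowhere vanishing map $u$. Since the domain is contractible, there is a smooth unit vector $\nu(t,x)$ that is Hermitian-orthogonal to $u$.

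Let $\kappa(t,x)\in[0,1]$ equal $1$ on $\{d\le t/2\}$ and $0$ on $\{d\ge t\}$. Set
\[
\gamma=u+w,\qquad w=\kappa\,e^{\ii\Lambda(t)x}\,\nu.
\]
Then $\gamma$ has no zeros. Differentiating $\omega(u,w)=0$ gives $\omega(u,w')=\omega(w,u')$, and hence
\[
\omega(\gamma,\gamma')\ge\omega(u,u')-2\kappa|u'|+\kappa^2\big(\Lambda-|\nu'|\big).
\]
On $\{t/2\le d\le t\}$ the first term is positive by \eqref{eq:omega}, so it dominates the second wherever $\kappa$ is small enough. On the rest of $\{d\le t\}$, the last term dominates if $\Lambda(t)$ is large. The required size of $\Lambda$ is locally bounded in $t$, so $\Lambda$ can be chosen smooth.
\end{proof}

\begin{proof}[Proof for $n=1$]
\emph{An argument for $z$.} The zero set of $z$ is compact, so finitely many of the functions in Definition \ref{def:twist} account for all but finitely many gaps. After adding multiples of $2\pi$, we can join them into a bounded non-decreasing function $\vartheta$ on all gaps of the packet.

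We count the two components of $J\setminus[p,p']$ as gaps too. Since $\cR(z)=0$, Proposition \ref{prop:expansion} bounds $(\arg z)'=\Omega(z)$. So on each of these two components, the direction of $z$ has a limit at the packet. We let $\vartheta$ be an argument of this limit, chosen to preserve monotonicity. Finally, we add $2\pi$ to $\vartheta$ on all gaps to the right of $p_0$.

By Lemma \ref{lem:ends}, the jump of $\vartheta$ at a zero of finite order $j$ in $(p,p')$ is congruent to $j\pi$ modulo $2\pi$. As $\vartheta$ is bounded, all but finitely many zeros of finite order have even order and no jump. Decrease $t_0$ so that $\{d\le5t_0\}$ misses the intervals $V_e$ around the exceptions.

Let $x$ be a point of a gap $G$ with $d(x)\le5t$. Moving from $x$ to the nearest point of $F$, we stay in $\{d\le5t\}$ and reach an endpoint of $G$, at which $z'=0$. On the way, $|\Omega(z)|=O(t^\infty)$. By Lemma \ref{lem:ends}, $z$ has an argument $\theta$ with
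\begin{equation}\label{eq:theta}
\theta(x)=\vartheta(G)+O(t^\infty)\qquad\text{on }G\cap\{d\le5t\},
\end{equation}
uniformly in $G$. It extends continuously over the zeros of finite order in this region.

\emph{An argument for $z^2_t$.} By \eqref{eq:rotate} and Lemma \ref{lem:stage2}, on $\{0<d\le5t\}$ the displacement $z^2_t$ has a smooth argument
\[
\theta_t=\theta+t^2\psi+O(t^4).
\]
Its $x$-derivative is positive by \eqref{eq:omega}.

Let $(y,y')$ be one of the finitely many components of $\{d<t/2\}$, so that $y'-y\ge t$. If it does not contain $p_0$, then $\psi(y')-\psi(y)\ge c't$ for some $c'>0$. Using \eqref{eq:theta} and the monotonicity of $\vartheta$, we get
\[
\theta_t(y')-\theta_t(y)\ge c't^3-O(t^4)>0.
\]
If it contains $p_0$, the difference is at least $2\pi-O(t^2)$.

\emph{Interpolation.} Fix $t_1>0$. By these inequalities, we can change $\theta_{t_1}$ inside the components of $\{d<t_1/2\}$ to a smooth function $\Theta$, defined across $F$, with $\Theta'>0$. For $t$ near $t_1$, use $\Theta+\beta(\theta_t-\theta_{t_1})$, where $\beta$ is a cut-off function that vanishes near $F$ and equals $1$ on $\{d\ge t_1/2\}$. This function has positive derivative and equals $\theta_t$ on $\{3t/4\le d\le5t\}$.

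Both conditions are convex, so a partition of unity in $t$ gives such a function $\Theta_t$ for all $t\in(0,t_0]$. Set $\gamma_t=\varrho_te^{\ii\Theta_t}$ on $\{d\le t\}$, where $\varrho_t$ is smooth and positive, and equals $|z^2_t|$ for $d\ge3t/4$.
\end{proof}

\subsection{Removing the flat zeros}\label{ssec:flat}
The curves $\gamma_t$ may behave badly as $t\to0$. We repair this by multiplying them by a small positive function, which does not change $\Omega$.

\begin{proof}[End of the proof of Theorem \ref{th:deform}]
Mollify $d$ at scale $t/2$, divide by $t$, and compose with a fixed cut-off function. This gives $\chi_t(x)\in[0,1]$, smooth for $t>0$, equal to $1$ on $\{d\le2t\}$ and to $0$ on $\{d\ge4t\}$. Each of its derivatives in $(t,x)$ is bounded by a power of $1/t$. For a sufficiently small function $\eps(t)$, define
\[
z_t=\big(1-\chi_t+\eps(t)\chi_t\big)\,\gamma_t=z^2_t-\chi_tz^2_t+\eps(t)\chi_t\gamma_t.
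\]
This has no zeros for $t>0$. All derivatives of $\chi_tz^2_t$ are $O(t^\infty)$, and the same holds for the last term by the choice of $\eps$. Hence $z_t$ extends smoothly to $t=0$, with $z_0=z$. We check the curvature in three regions, using Proposition \ref{prop:expansion}.
\begin{itemize}
\item Suppose that $d(x)\le t$. For small $\eps$ we have $z_t=\eps\gamma_t$ on $V(x)$, and $\cQ(z_t)\ge\Omega(\gamma_t)-C_0\eps\sup|\gamma_t''|>0$.
\item Suppose that $t\le d(x)\le5t$. Then $\Omega(z_t)=\Omega(z^2_t)\ge ct^2/4$, while $z_t''=O(t^\infty)$ on $V(x)\subset\{d\le6t\}$. So $\cQ(z_t)>0$.
\item Suppose that $d(x)\ge5t$. Then $V(x)$ has radius at most $2C_0\eps_nd(x)\le d(x)/5$, so it lies in $\{d\ge4t\}$. Hence $\cR(z_t)(x)=\cR(z^2_t)(x)$.
\end{itemize}
Together with Lemma \ref{lem:stage2}, this proves (2) and (3).
\end{proof}

\section{Globalising the deformation}\label{sec:global}
We now prove Theorem \ref{th:main}. The implication (1)$\Rightarrow$(2) is trivial, and (2)$\Rightarrow$(3) is Theorem \ref{th:obstruction}. We assume (3) and construct a smooth deformation. By Reeb stability, no leaf is a sphere.

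Appendix \ref{app} associates to a positive confoliation $\xi$ an open set $O(\xi)$. By Proposition \ref{prop:linear}, it suffices to find a smooth family of positive confoliations $\xi_t$ with $\xi_0=T\ff$ and $O(\xi_t)=M$ for $t>0$.

Recall that every non-empty closed union of leaves contains a minimal set, which is a compact leaf, an exceptional minimal set or all of $M$. We use the following classical results on cooriented $C^2$ foliations of codimension one on closed manifolds.
\begin{itemize}
\item[(S1)] An exceptional minimal set contains a hyperbolic loop \cite{Sac}.
\item[(S2)] A foliation without holonomy is homeomorphic to one defined by a closed non-singular $1$-form \cite{Sac}.
\item[(G)] If all leaves are dense and some leaf has holonomy, then there is a hyperbolic loop. This is due to Ghys; see \cite[Chapter 1]{ET}.
\end{itemize}

\subsection{All leaves are compact}
In this case $\ff$ is given by a fibration $x:M\to\rr/\zz$, and we use the familiar quadratic deformation. The groups $H^1$ of the fibres form a flat symplectic bundle over the circle, of rank at least two. Choose a nowhere vanishing section and a compatible complex structure, and rotate the section many times. We obtain a section $[a_x]$ with $\int a_x\wedge\partial_xa_x<0$ on every fibre.

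Represent it by a $1$-form $a$ on $M$ that is closed on the fibres. Then $a\wedge da=dx\wedge\sigma$, where the integral of $\sigma$ over a fibre is $-\int a_x\wedge\partial_xa_x>0$. By fibrewise Hodge theory, there is a $1$-form $b$ such that $\sigma+db$ is positive on every fibre. The form $\alpha_t=dx+ta+t^2b$ then satisfies
\[
\alpha_t\wedge d\alpha_t=t^2\,dx\wedge(\sigma+db)+O(t^3),
\]
which is positive for small $t>0$.

\subsection{Some leaves are compact, but not all}
Apply Lemma \ref{lem:packets}, and ignore the packets that are leaves of order one. Give the remaining packets disjoint neighbourhoods $N^+$.

For each of them, choose a compact interval $J^+$ around $[p,p']$ that contains no further zeros of $z$. We take it so small that the lifts of the loops $a_m,b_m$ starting in $J^+$ stay in $N^+$. Then choose a neighbourhood $N$ of the packet whose closure is carried into the interior of $J^+$, within $N^+$, by parallel transport along paths of bounded length. These properties persist for plane fields close to $T\ff$.

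Theorem \ref{th:deform} and Proposition \ref{prop:realise}, with $J\subset J^+$, give a smooth family $\xi_t$ of positive confoliations. Fix a small $t>0$ and write $O=O(\xi_t)$.

We first show that each $N$ lies in $O$. By Lemma \ref{lem:linear}(1), $O$ contains $J_0$. Let $(y,y')$ be the component containing $J_0$ of the intersection of $O$ with the transversal, and suppose that $y'\in J^+$. Let $h$ be one of the perturbed generators. Then $h(p)\in J_0$, the interval $h([p,y'))$ lies in $O$, and $h(y')\notin O$. This forces $h(y')=y'$. Hence $z_t(y')=0$, which is impossible. In the same way $y\notin J^+$. So $J^+\subset O$, and therefore $N\subset O$.

It follows that $\xi_t=T\ff$ near $M\setminus O$. By Lemma \ref{lem:linear}(3), $M\setminus O$ is a closed union of leaves of $\ff$. A minimal set in it would be exceptional or a leaf of order one. In both cases it would contain a hyperbolic loop, contradicting Lemma \ref{lem:linear}(2). Hence $O=M$.

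\subsection{No leaf is compact}
If every minimal set contains a hyperbolic loop, then $O(T\ff)=M$ by Lemma \ref{lem:linear}, and we take the constant family. By (S1) and (G), it remains to treat foliations with dense leaves and no holonomy.

\begin{lemma}
Such a foliation is a foliation by planes, a foliation by cylinders, or has leaves of positive genus.
\end{lemma}
\begin{proof}
By (S2) we may assume that $\ff=\ker\omega_0$, with $\omega_0$ closed. The flow of a vector field $W$ with $\omega_0(W)=1$ identifies all leaves with one surface $L$. The period group $\Gamma$ of $\omega_0$ has rank $r\ge2$. The flow identifies the $\Gamma$-cover of $M$ with $L\times\rr$.

Following Tischler \cite{Tis}, choose a nearby closed form $\omega_1$ whose periods are rational and factor through $\Gamma$, with $\omega_1(W)>0$. A level set of its primitive on the cover meets each flow line once, so it is diffeomorphic to $L$. The kernel of the period map of $\omega_1$ on $\Gamma$ is isomorphic to $\zz^{r-1}$, and it acts properly and cocompactly on this level set. Thus $L$ has one or two ends. If $L$ has genus zero, it is a plane or a cylinder.
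\end{proof}

By our hypothesis, some leaf contains a one-holed torus $S$. As there is no holonomy, $S$ has a neighbourhood $S\times(-2,2)$ on which $\ff=\ker dx$. Choose a closed $1$-form $\eta$ supported in the interior of $S$, with period $1$ along some loop. Let $\chi$ be positive on $(-1,1)$ and zero elsewhere. The forms
\[
dx+t\,x\chi(x)\,\eta
\]
are integrable, and define a smooth family of foliations $\xi_t$ of $M$.

For $t>0$, the holonomy of this loop contracts $(-1,1)$ to a hyperbolic fixed point. By Lemma \ref{lem:linear}, $O(\xi_t)$ contains $S\times(-1,1)$, and its complement is a closed union of leaves of $\ff$. All these leaves are dense, so $O(\xi_t)=M$. This completes the proof of Theorem \ref{th:main}. \qed

\appendix
\section{Linear deformations}\label{app}
The arguments in this appendix go back to \cite{Alt,ET}. We include proofs of the versions that we use.

Let $\xi=\ker\alpha$ be a positive confoliation, and let $Z$ be the zero set of $\alpha\wedge d\alpha$. For a $1$-form $\beta$, set
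\[
L\beta=\alpha\wedge d\beta+\beta\wedge d\alpha.
\]
We identify $3$-forms with functions using a volume form.

\begin{definition}
The open set $O(\xi)$ consists of $M\setminus Z$, together with the points $q$ for which some $\beta$ satisfies $L\beta\ge0$ on $Z$ and $L\beta(q)>0$.
\end{definition}

\begin{lemma}\label{lem:linear}
The set $O(\xi)$ has the following properties.
\begin{enumerate}
\item A piecewise regular path tangent to $\xi$ that meets $O(\xi)$ is contained in it.
\item If $\xi$ is integrable near a hyperbolic loop, then the loop lies in $O(\xi)$.
\item If $\xi=T\ff$ at every point of $M\setminus O(\xi)$, then this set is a union of leaves of $\ff$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to consider a short tangent arc from a point $q$ to a point $q'\in O(\xi)$. Choose oriented coordinates in which the arc is a $y_2$-line and $\alpha=\lambda(dx-H\,dy_1)$. For $\beta_1=-\lambda\varphi\,dy_1$ we have
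\[
L\beta_1=\lambda^2\,\partial_{y_2}\varphi\;dy_1\wedge dy_2\wedge dx.
\]
Choose $\varphi$ with compact support, so that $\partial_{y_2}\varphi$ is positive at $q$ and is negative only in a very small neighbourhood of $q'$. If $q'\notin Z$, this shows that $q\in O(\xi)$. Otherwise, add a large multiple of the form that witnesses $q'\in O(\xi)$.

(2) Take the loop immersed, and thicken it to an immersed solid torus with $y_1\in S^1$ and $\alpha=\lambda(dx-H(y_1,x)\,dy_1)$. Here $H(y_1,0)=0$. After rescaling $x$ by a function of $y_1$, the derivative $\partial_xH(y_1,0)$ is a non-zero constant. Let $\varphi(y_2,x)$ be a bump function with small support that is non-increasing in $|x|$. Then
\[
L(\lambda\varphi\,dy_2)=\lambda^2\big(H\,\partial_x\varphi-\varphi\,\partial_xH\big)\,dy_1\wedge dy_2\wedge dx.
\]
This does not change sign, and it is non-zero along the loop. Choose the sign of the form accordingly, and push it forward to $M$ by summing over the sheets of the immersion.

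(3) Let $W$ be a vector field tangent to $\ff$, and let $W'$ be its orthogonal projection to $\xi$. By (1), the flow of $W'$ preserves $M\setminus O(\xi)$. On this set $W'=W$, so the flow of $W$ preserves it too.
\end{proof}

\begin{proposition}\label{prop:linear}
Let $\xi_t=\ker\alpha_t$, $t\in[0,t_0]$, be a smooth family of positive confoliations with $\xi_0=T\ff$. If $O(\xi_t)=M$ for all $t>0$, then $\ff$ has a smooth deformation.
\end{proposition}
\begin{proof}
Fix $t_1>0$. By compactness, a finite sum of the forms in the definition of $O(\xi_{t_1})$ satisfies $L_{t_1}\beta>0$ on $Z_{t_1}$. Then $L_t\beta>0$ on $Z_t$ for all $t$ near $t_1$. This condition is convex in $\beta$, so a partition of unity gives a smooth family $\beta_t$, $t\in(0,t_0]$, that satisfies it.

The contact condition for $\alpha_t+\eps\beta_t$ reads
\[
\alpha_t\wedge d\alpha_t+\eps L_t\beta_t+\eps^2\beta_t\wedge d\beta_t>0.
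\]
The first term is non-negative, and it is positive away from $Z_t$. The second is positive near $Z_t$. So the inequality holds for all small $\eps>0$, locally uniformly in $t>0$. Taking $\eps=\eps(t)$ sufficiently small gives a smooth deformation.
\end{proof}

\end{document}
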